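\documentclass[reqno]{amsart}
\usepackage{amssymb,enumitem}
\newtheorem{mainresult}{Theorem}
\newtheorem{maincorollary}[mainresult]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\bias}{\operatorname{bias}}
\newcommand{\cV}{\mathcal V}

\title{On tangles that no vertex set induces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $k\ge 2436$ there is a graph with a $k$-tangle that no vertex set induces by majority vote. This answers a question of Diestel, Hundertmark and Lemanczyk. Bounded weights do not help: some $k$-tangles need a vertex of weight $\Omega(k^{1/12})$, while total weight $O(k^3\log k)$ always suffices. We also prove that every $k$-tangle is the lift of a $k$-tangle in a topological minor of size polynomial in $k$, where the previous bound was $O(3^{k^{k^5}})$. In particular, the excluded minors for graphs of bounded branch-width have polynomial size.
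\end{abstract}

\maketitle

\section{Introduction}

\subsection{Tangles and majority votes}
Robertson and Seymour \cite{GMX} introduced tangles to locate the highly connected regions of a graph. A \emph{$k$-tangle} $\tau$ in a graph $G$ contains exactly one of $(A,B)$ and $(B,A)$ for every separation $\{A,B\}$ of order less than $k$, in such a way that no three $(A_i,B_i)\in\tau$ satisfy $G[A_1]\cup G[A_2]\cup G[A_3]=G$. For $(A,B)\in\tau$ we call $A$ a \emph{small side} of $\tau$.

The standard examples come from a large clique or grid, and the small side is then the one that holds fewer of its vertices. In general, a set $X\subseteq V(G)$ \emph{induces} $\tau$ if $|X\cap A|<|X\cap B|$ for all $(A,B)\in\tau$. Diestel, Hundertmark and Lemanczyk asked whether this accounts for all tangles.

\begin{problem}[\cite{DHL}]\label{prob}
Does every tangle in a graph have a vertex set that induces it?
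\end{problem}

The answer is positive for $k\le3$ \cite{Elb,Grohe}, in $(k-1)$-connected graphs with at least $4(k-1)$ vertices \cite{Elb}, and for $k$-tangles that extend to $2k$-tangles \cite{DEJ}. Elbracht, Kneip and Teegen \cite{EKT} proved that every tangle is induced by a \emph{weight function}, that is, by a map $w\colon V(G)\to\mathbb N=\{0,1,\dots\}$ with $w(A)<w(B)$ for all $(A,B)\in\tau$. Albrechtsen, von Bergen, Jacobs, Knappe and Wollan \cite{ABJKW} reduced Problem~\ref{prob} for $k$-tangles to graphs with $O(3^{k^{k^5}})$ edges. They deduced that the total weight $w(V(G))$ can be bounded by some function of $k$.

\subsection{Our contributions to Problem~\ref{prob}}
We answer Problem~\ref{prob} in the negative.

\begin{mainresult}\label{thm:counter}
For every integer $k\ge2436$ there is a graph with a $k$-tangle that is not induced by any set of vertices.
\end{mainresult}

One might still hope that weights below some absolute constant always suffice. They do not, and the weights required grow polynomially with $k$.

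\begin{mainresult}\label{thm:lower}
For every integer $k\ge1$ there is a graph with a $k$-tangle $\tau$ such that every weight function inducing $\tau$ gives some vertex weight at least $k^{1/12}/400$.
\end{mainresult}

\begin{mainresult}\label{thm:upper}
Every tangle of order $k\ge2$ in a graph is induced by a weight function of total weight $O(k^3\log k)$.
\end{mainresult}

We do not determine the optimal exponents, and Problem~\ref{prob} remains open for $4\le k\le2435$.

\subsection{A polynomial reduction}
Theorem~\ref{thm:upper} also leads to a polynomial bound in the main theorem of \cite{ABJKW}. A tangle of order at least $3$ in a topological minor of $G$ determines a tangle of the same order in $G$, its \emph{lift}; see \cite[Section~2.4]{ABJKW}.

\begin{mainresult}\label{thm:minor}
There is a function $M(k)\in O(k^{82})$ with the following property. Every tangle $\tau$ of order $k\ge3$ in a graph $G$ is the lift of a $k$-tangle $\tau'$ in a connected topological minor of $G$ with fewer than $M(k)$ edges. Moreover, every weight function that induces $\tau'$ induces $\tau$ when extended by zero.
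\end{mainresult}

A graph with a $k$-tangle has at least $k$ vertices, so only the exponent can be improved. As in \cite{ABJKW}, the core of the proof is the deletion of a single edge.

\begin{mainresult}\label{thm:edge}
There is a function $M(k)\in O(k^{82})$ with the following property. If $\tau$ is a tangle of order $k\ge3$ in a graph $G$ with minimum degree at least $3$ and at least $M(k)$ edges, then for some edge $e$ the graph $G-e$ has a $k$-tangle containing $\tau$.
\end{mainresult}

For $k\ge3$, a graph has a $k$-tangle if and only if its branch-width is at least $k$ \cite[(4.3)]{GMX}. Thus Theorem~\ref{thm:minor} has the following consequence.

\begin{maincorollary}
The excluded minors for the graphs of branch-width at most $k$ have $O(k^{82})$ edges.
\end{maincorollary}

The closest earlier result we know is the bound $(6^k-1)/5$ of Geelen, Gerards, Robertson and Whittle \cite{GGRW}, which holds for matroids.

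\subsection{Overview of the proofs}
For Theorems~\ref{thm:counter} and~\ref{thm:lower} we build a tangle around several groups of $n$ separations each. If $w$ induces the tangle, then each of these separations is won by a margin of at least $1$. Adding up the margins in a group gives one linear inequality for $w$. Almost all vertices contribute at most zero to each of these sums, so only a few special vertices matter. We arrange that their inequalities have no solution in small integers. Summing margins is also how \cite{EKT} rules out weight functions for edge-tangles of hypergraphs.

For Theorem~\ref{thm:upper} we make the argument of \cite{EKT} quantitative and then sample vertices at random.

For Theorem~\ref{thm:edge} we use the support of the resulting weight function to find polynomially many edges that no three small sides cover. It is then enough to preserve the connectivity between sets of ends of these edges. There are exponentially many such requirements, but a dimension argument shows that polynomially many of them account for all the edges that cannot be deleted.

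\subsection{How the paper is organised}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:build} contains the construction, which we apply in Section~\ref{sec:lower} to prove Theorems~\ref{thm:counter} and~\ref{thm:lower}. Theorem~\ref{thm:upper} is proved in Section~\ref{sec:upper}. Sections~\ref{sec:witness} and~\ref{sec:edge}, which do not use the construction, prove Theorems~\ref{thm:minor} and~\ref{thm:edge}.

\section{Preliminaries}\label{sec:prelim}

All graphs are finite.

\subsection{Separations and tangles}
A \emph{separation} of $G=(V,E)$ is a pair $(A,B)$ of vertex sets with $G[A]\cup G[B]=G$. Its \emph{separator} is $A\cap B$ and its \emph{order} is $|A\cap B|$. We often identify $(A,B)$ with the function $\sigma=\mathbf 1_A-\mathbf 1_B\colon V\to\{-1,0,1\}$ and write $|\sigma|$ for its order, the number of its zeros. Separations are ordered pointwise. The pointwise maximum $\sigma\vee\rho$ and minimum $\sigma\wedge\rho$ of two separations are separations, and
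\begin{equation}\label{eq:mod}
|\sigma\vee\rho|+|\sigma\wedge\rho|=|\sigma|+|\rho|.
\end{equation}
A $k$-tangle $\tau$ contains $(\emptyset,V)$ and does not have $V$ as a small side. The definition also gives the following two standard properties.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} If $\sigma\le\rho\in\tau$ and $|\sigma|<k$, then $\sigma\in\tau$.
\item\label{T2} If $\sigma,\rho\in\tau$ and $|\sigma\vee\rho|<k$, then $\sigma\vee\rho\in\tau$.
\end{enumerate}

\subsection{Disjoint paths}
For $X,Y\subseteq V$ let $\kappa_G(X,Y)$ be the maximum number of disjoint $X$--$Y$ paths, trivial paths included. By Menger's theorem this is the least order of a separation $(A,B)$ with $X\subseteq A$ and $Y\subseteq B$.

Given a loopless digraph, let $\mathbf X$ be its adjacency matrix with a separate indeterminate for each edge. Its \emph{walk matrix} is $\mathbf W=(\mathrm{Id}-\mathbf X)^{-1}=\sum_{\ell\ge0}\mathbf X^\ell$. The entries of $\mathbf W$ are rational functions as well as formal power series. The following is Mason's representation of gammoids \cite{Mason}.

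\begin{lemma}\label{lem:mason}
The rank of the submatrix $\mathbf W[X,Y]$ is the maximum number of disjoint directed $X$--$Y$ paths.
\end{lemma}

\begin{proof}
Let $|X|=|Y|$. By Jacobi's identity, $\det\mathbf W[X,Y]\ne0$ if and only if deleting the rows $Y$ and the columns $X$ from $\mathrm{Id}-\mathbf X$ leaves a non-singular matrix. The non-zero terms of the determinant of that matrix correspond to the systems of $|X|$ paths from $X$ to $Y$ and some directed cycles, all disjoint. Different systems give different monomials, so nothing cancels. Now apply this to all square submatrices.
\end{proof}

\section{Building tangles from voters}\label{sec:build}

\subsection{Cells and voters}
Fix integers $r\ge1$ and $m\ge3$, and put $n=2m$. Let $I$ be a set of \emph{indices}, partitioned into \emph{groups} $I_1,\dots,I_r$ of size $n$. A \emph{cell} is a set $x\subseteq I$ with $1\le|x\cap I_g|\le m$ for all $g$. Let $\Omega$ be the set of cells, let $\Omega_i$ be the set of cells containing $i$, and write $\overline Y=\Omega\setminus Y$ for $Y\subseteq\Omega$. We use the following observation repeatedly.
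\begin{enumerate}[label=$(\ast)$]
\item\label{cell} If $P,Q\subseteq I$ are disjoint, and $|P\cap I_g|\le m$ and $|Q\cap I_g|<n$ for all $g$, then some cell contains $P$ and avoids $Q$.
\end{enumerate}

A \emph{voter} is a pair $t=(P,Q)$ of disjoint subsets of $I$ with $|P\cap I_g|\le m-2$ and $|Q\cap I_g|\le n-2$ for all $g$. We put
\[
\bias_g(t)=|P\cap I_g|-|Q\cap I_g|,\qquad
\Omega(t)=\{x\in\Omega: P\subseteq x,\ x\cap Q=\emptyset\}.
\]
A set $Y\subseteq\Omega$ \emph{splits} $t$ if $\Omega(t)$ meets both $Y$ and $\overline Y$. For distinct indices $a,b$ in the same group, the voter $(\{a\},\{b\})$ is the \emph{arc} $a\to b$, with \emph{tail} $a$ and \emph{head} $b$. Arcs have bias zero in every group.

Let $\cV$ be a finite family of voters, with repetitions allowed. Let $u(Y)$ be the number of its members not split by $Y$. Let $p_i$ count its members with $i\in P$, and $q_i$ those with $i\in Q$. For $i\ne j$, let $\gamma_{ij}$ be the number of members with $i,j\in P$ minus the number with $i,j\in Q$. By \ref{cell}, a voter with $i\notin P$ has a cell outside $\Omega_i$, and a voter with $i,j\notin Q$ has a cell in $\Omega_i\cap\Omega_j$. Hence
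\begin{equation}\label{eq:u}
u(\Omega_i)=p_i+q_i,\qquad u(\Omega_i\cap\Omega_j)=q_i+q_j+\gamma_{ij}.
\end{equation}

The aim of this section is the following result.

\begin{proposition}\label{prop:build}
Let $\cV$ be a family of voters and $\theta$ an integer such that
\begin{enumerate}[label=\textup{(V\arabic*)}]
\item\label{V1} $u(\Omega_i)=\theta$ for all $i\in I$;
\item\label{V2} $u(\Omega_i\cap\Omega_j)<\theta$ for all distinct $i,j\in I$;
\item\label{V3} every $Y\subseteq\Omega$ with $u(Y)\ge\theta$ leaves at least $2n-2$ distinct arcs unsplit.
\end{enumerate}
Then for every $k>|\cV|-\theta$ there is a graph that has the members of $\cV$ among its vertices, and a $k$-tangle $\tau$ in it, such that every weight function $w$ inducing $\tau$ satisfies
\begin{equation}\label{eq:bias}
\sum_{t\in\cV}w(t)\bias_g(t)\ge n\qquad\text{for }g=1,\dots,r.
\end{equation}
\end{proposition}

\subsection{Big sets of cells}
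The \emph{stars} at $i$ are the set $\Out(i)$ of arcs with tail $i$ and the set $\In(i)$ of arcs with head $i$. They have $n-1$ arcs each, and we call them \emph{opposite}. The sets $\Omega(e)$ with $e\in\Out(i)$ have union $\Omega_i$, and those with $e\in\In(i)$ have union $\overline{\Omega_i}$.

Two arcs \emph{clash} if the head of one is the tail of the other. So the arcs that clash with $a\to b$ are those in $\In(a)\cup\Out(b)$. By \ref{cell}, any three arcs of which no two clash have a common cell.

\begin{lemma}\label{lem:stars}
\begin{enumerate}[label=\textup{(\roman*)}]
\item An arc outside a star clashes with at most one arc of the opposite star.
\item Let $E$ and $E'$ be sets of at least two arcs, not both of size two. If every arc of $E$ clashes with every arc of $E'$, then $E$ and $E'$ lie in opposite stars.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate from the definition. If $E$ contains two arcs of a star $S$, then $E'$ lies in the opposite star by (i), and hence $E\subseteq S$ by (i) again. The same holds with $E$ and $E'$ exchanged. Otherwise both sets have at most one arc in each star. As each of them is covered by two stars, both then have size two.
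\end{proof}

For $Y\subseteq\Omega$ let $E(Y)$ be the set of all arcs $e$ with $\Omega(e)\subseteq Y$. Call $Y$ \emph{cheap} if $u(Y)\ge\theta$. A cheap set $Y$ is \emph{big} if $Y=\Omega_i$ for some $i$ or $|E(Y)|\ge2n-3$.

\begin{lemma}\label{lem:big}
Assume \ref{V1}--\ref{V3}. If $Y$ is cheap, then $Y$ or $\overline Y$ is big. Any three big sets have a common cell.
\end{lemma}

\begin{proof}
Let $Y$ be cheap. Every arc of $E(Y)$ clashes with every arc of $E(\overline Y)$, and by \ref{V3} the two sets have at least $2n-2$ arcs together. If one of them has at most one arc, we are done. Otherwise they lie in opposite stars by Lemma~\ref{lem:stars}, and by their size they are these stars. Then $Y$ or $\overline Y$ is some $\Omega_i$.

Now suppose that $Y_1,Y_2,Y_3$ are big and have no common cell. Put $E_s=E(Y_s)$. Then there are no $e_1\in E_1$, $e_2\in E_2$, $e_3\in E_3$ of which no two clash.

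Some $E_s$ contains three arcs of one star. For if not, then no $Y_s$ has the form $\Omega_i$, so $|E_s|\ge2n-3\ge9$ for all $s$. Moreover, every arc then clashes with at most four arcs of each $E_s$, and we could choose $e_1,e_2,e_3$ greedily.

So we may assume that $E_1$ contains three arcs of a star $S$. If any of the three sets has the form $\Omega_i$, we choose the numbering and $S$ so that $Y_1=\Omega_i$ and $S=\Out(i)$. Let $S'$ be the star opposite to $S$.

Every $e_2\in E_2\setminus S'$ clashes with every $e_3\in E_3\setminus S'$, as otherwise Lemma~\ref{lem:stars}(i) would leave a choice for $e_1\in E_1\cap S$. Both $E_2\setminus S'$ and $E_3\setminus S'$ have at least $n-2$ arcs. This is clear if $|E_s|\ge 2n-3$, and if $Y_s=\Omega_l$ it holds because $\Out(l)$ has at most one arc in $S'=\In(i)$. By Lemma~\ref{lem:stars}(ii) we may therefore assume that, for some index $j$,
\[
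E_2\subseteq S'\cup\Out(j)\qquad\text{and}\qquad E_3\subseteq S'\cup\In(j).
\]

Suppose first that no $Y_s$ has the form $\Omega_i$. Then $E_2$ and $E_3$ each miss at most one arc of $S'$, so they share at least $n-3\ge2$ of its arcs. The set $E_1$ has an arc $e_1\notin S$, which clashes with at most one of these. Taking another one as $e_2=e_3$ gives a contradiction.

Hence $Y_1=\Omega_i$ and $E_3\subseteq\In(i)\cup\In(j)$, where $j\ne i$ since $E_3\setminus S'\neq\emptyset$. The arcs in $E_3$ have only two different heads, so $Y_3$ is not of the form $\Omega_l$. Thus $|E_3|\ge2n-3$, and $E_3$ has at least two arcs in each of $\In(i)$ and $\In(j)$. By Lemma~\ref{lem:stars}(i), no arc clashes with all of $E_3$, so $E(\overline{Y_3})=\emptyset$. Now \ref{V3} gives $E_3=\In(i)\cup\In(j)$, and hence $\overline{Y_3}\subseteq\Omega_i\cap\Omega_j$.

Conversely, let $x\in\Omega_i\cap\Omega_j$. The set $E_2$ misses at most one arc of $\Out(j)$, while $x$ avoids at least $m$ indices in the group of $j$. So $x\in Y_2$. As also $x\in Y_1$, we have $x\notin Y_3$. Therefore $\overline{Y_3}=\Omega_i\cap\Omega_j$. This set is cheap, contrary to \ref{V2}.
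\end{proof}

\subsection{The graph}

\begin{proof}[Proof of Proposition~\ref{prop:build}]
The voter $(\emptyset,\emptyset)$ has bias zero and is split by every set other than $\emptyset$ and $\Omega$. Adding copies of it thus preserves \ref{V1}--\ref{V3}, so we may assume that $k=|\cV|-\theta+1$.

Let $G$ have a vertex for each member of $\cV$ and a clique $C_x$ of size $3k$ for each cell $x$, all disjoint. Join $t\in\cV$ to all of $C_x$ whenever $x\in\Omega(t)$.

Let $(A,B)$ be a separation of $G$ of order less than $k$. Each $C_x$ is contained in exactly one of $A$ and $B$. Put $Y(A,B)=\{x: C_x\subseteq B\}$, so that $Y(B,A)=\overline{Y(A,B)}$. A voter split by $Y(A,B)$ has neighbours in both $A\setminus B$ and $B\setminus A$, and so lies in $A\cap B$. Hence $u(Y(A,B))\ge|\cV|-(k-1)=\theta$, that is, $Y(A,B)$ is cheap.

Let $\tau$ consist of those $(A,B)$ of order less than $k$ for which $Y(A,B)$ is big. By Lemma~\ref{lem:big}, it contains exactly one of $(A,B)$ and $(B,A)$. For any three of its elements there is a cell $x$ such that $C_x$ lies in all three sides $B$. Each of the three small sides has fewer than $k$ vertices in $C_x$, so they do not cover $C_x$. Thus $\tau$ is a $k$-tangle.

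For $i\in I$ put
\[
A_i=\{(P,Q)\in\cV: i\notin P\}\cup\bigcup_{x\not\ni i}C_x,\qquad
B_i=\{(P,Q)\in\cV: i\notin Q\}\cup\bigcup_{x\ni i}C_x.
\]
This is a separation of order $|\cV|-p_i-q_i=k-1$ with $Y(A_i,B_i)=\Omega_i$, so it lies in $\tau$. If $w$ induces $\tau$, then $w(B_i)-w(A_i)\ge1$. Sum this over $i\in I_g$. A voter $t$ contributes $w(t)\bias_g(t)$, and a vertex $v\in C_x$ contributes $w(v)(2|x\cap I_g|-n)\le0$. This proves \eqref{eq:bias}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:counter} and~\ref{thm:lower}}\label{sec:lower}

We obtain \ref{V2} by the following operation, which is available when $m\ge4$. Take two arcs $a\to b$ and $c\to d$ in $\cV$ with four distinct ends. To \emph{merge} them is to replace them by the single voter $(\{a,c\},\{b,d\})$. The new voter has bias zero in every group. All $p_i$ and $q_i$ are unchanged, $\gamma_{ac}$ rises by one, $\gamma_{bd}$ falls by one, and all other $\gamma_{ij}$ are unchanged.

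\subsection{A tangle that no vertex set induces}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $r=2$ and $n=10$, with groups $I_1=\{1,\dots,10\}$ and $I_2=\{1',\dots,10'\}$. Call $(\{i\},\emptyset)$ the \emph{single} at $i$. Form a family of voters as follows.
\begin{itemize}
\item Take $15$ copies of each of the $180$ arcs. Discard one copy of $2\to1$, and one copy of $(a+1)'\to a'$ for each $a=2,\dots,8$.
\item Add the voter $z=(\{1,2,3\},\{1',\dots,8'\})$.
\item Add a single at every index except $3$ and $1'$, and a second single at each of $3',\dots,9'$. This makes $9$ singles in $I_1$ and $16$ in $I_2$.
\end{itemize}
Then $(p_1,q_1)=(137,134)$ and $(p_{1'},q_{1'})=(135,136)$, while $(p_i,q_i)=(136,135)$ for all other $i$. So \ref{V1} holds with $\theta=271$.

By \eqref{eq:u}, condition \ref{V2} says that $\gamma_{ij}\le270-q_i-q_j$. The right-hand side is $1$ for the pairs containing $1$ but not $1'$, it is $-1$ for the pairs containing $1'$ but not $1$, and it is $0$ otherwise. So far $\gamma_{ij}$ is $1$ inside $\{1,2,3\}$, it is $-1$ inside $\{1',\dots,8'\}$, and it is $0$ otherwise. The inequality therefore fails only for the twelve pairs in the first row below, each time by one. It is strict for the pairs in the second row.
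\[
\begin{array}{c|cccc}
Q&\{a,1'\}\ \ (2\le a\le10)&\{2,3\}&\{1',9'\}&\{1',10'\}\\\hline
P&\{1,a'\}\ \ (2\le a\le10)&\{1,4\}&\{2',3'\}&\{2',4'\}
\end{array}
\]
Perform twelve merges that create these twelve voters $(P,Q)$, and let $\cV$ be the resulting family. It satisfies \ref{V1} and \ref{V2}, and $|\cV|=2700-8+1+25-12=2706$.

For \ref{V3}, suppose that $Y$ leaves at most $17$ distinct arcs unsplit. If a single at $i$ is unsplit, then so are the nine arcs of $\Out(i)$. This can happen for only one index $i$, so at most two singles are unsplit. Counting also $z$ and the twelve merged voters, we get $u(Y)\le17\cdot15+2+13=270<\theta$.

So Proposition~\ref{prop:build} applies to every $k>2706-271=2435$. Suppose that a set $X$ induces the tangle it provides. The only voters of non-zero bias are $z$ and the singles. As there are only nine singles in $I_1$, inequality \eqref{eq:bias} for $g=1$ forces $z\in X$. But then its left-hand side for $g=2$ is at most $16-8<10$, a contradiction.
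\end{proof}

\subsection{Forcing large weights}
The next lemma turns a system of linear inequalities into a tangle, provided that the system has a solution with enough slack.

\begin{lemma}\label{lem:realise}
Let $m\ge4$ and $n=2m$. Let $s,d^1,\dots,d^r\in\mathbb Z^N$ satisfy, for all $g$ and $v$,
\[
|d^g_v|\le\min\{s_v-2,\ m-s_v\}\qquad\text{and}\qquad\langle s,d^g\rangle\ge m^2.
\]
Then for every $k\ge4Nr^3n^4$ there is a graph with a $k$-tangle $\tau$ and distinct vertices $t_1,\dots,t_N$ such that every $w$ inducing $\tau$ satisfies $\sum_v d^g_v\,w(t_v)>0$ for all $g$.
\end{lemma}

\begin{proof}
For each $v$ choose a voter $t_v=(P,Q)$ with
\[
|P\cap I_g|=m-s_v+d^g_v\qquad\text{and}\qquad|Q\cap I_g|=m-s_v-d^g_v
\]
for all $g$. Then $\bias_g(t_v)=2d^g_v$. In each group, pair up the $2s_v$ indices outside $P\cup Q$ into $s_v$ arcs, and add these arcs to the family. Finally add $L=4Nr^2n^2$ further copies of every arc. Now \ref{V1} holds with $\theta=2(n-1)L+N$.

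Put $\delta_i=p_i-q_i$, so that $|\delta_i|\le N$ and $\sum_{i\in I_g}\delta_i=2\sum_vd^g_v$. Condition \ref{V2} asks that none of the integers
\[
\xi_{ij}=q_i+q_j+\gamma_{ij}-(\theta-1)=1+\gamma_{ij}-\tfrac12(\delta_i+\delta_j)
\]
be positive. At present they are at most $2N+1$. Sort the pairs $\{i,j\}$ into \emph{blocks} according to the groups containing $i$ and $j$. For $g\ne h$ we have
\begin{align*}
\sum_{i\in I_g,\,j\in I_h}\xi_{ij}
&=n^2+\sum_v2(m-s_v)(d^g_v+d^h_v)-n\sum_v(d^g_v+d^h_v)\\
&=n^2-2\langle s,d^g+d^h\rangle\le0,
\end{align*}
and within one group
\begin{align*}
\sum_{\{i,j\}\subseteq I_g}\xi_{ij}
&=\binom n2+\sum_v\bigl(2(m-s_v)-1\bigr)d^g_v-(n-1)\sum_vd^g_v\\
&=\binom n2-2\langle s,d^g\rangle\le0.
\end{align*}
So whenever $\xi$ is positive at some pair, it is negative at another pair of the same block. The block has a third pair disjoint from both. By way of this third pair, two merges move one unit of $\xi$ from the first pair to the second. Thus we reach \ref{V2} after at most $2(2N+1)\binom{rn}2\le3Nr^2n^2$ merges, and we never run out of arcs.

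Apart from what is left of the $L$ copies of each arc, the final family $\cV$ has at most $N+Nrm+3Nr^2n^2<L$ members. If $Y$ leaves at most $2n-3$ distinct arcs unsplit, then $u(Y)<(2n-3)L+L<\theta$, so \ref{V3} holds. Moreover $|\cV|\le rn^2L=4Nr^3n^4$. All voters other than the $t_v$ have bias zero, so the result follows from Proposition~\ref{prop:build}.
\end{proof}

We apply this to a system built from a Hadamard matrix, as in the classical lower bound for discrepancy.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
If $k<2^{58}$, then $k^{1/12}/400<1$ and any $k$-tangle will do. Otherwise let $\lambda\ge8$ be the largest power of two with $2^{22}\lambda^{12}\le k$. Then $k^{1/12}<8\lambda$. Put $h=\lambda^2$, and let $H$ be an $h\times h$ Hadamard matrix whose first row is all ones. Its other rows sum to zero.

Take $N=32h$ variables, divided into $2h$ sets of $16$. Denote the sums of the variables in these sets by $a_1,\dots,a_h,b_1,\dots,b_h$. Let $d^1,\dots,d^r$, with $r=2h$, be the coefficient vectors of the linear forms
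\begin{gather*}
\frac\lambda2\Bigl(a_g\pm\sum_vH_{gv}(b_v-a_v)\Bigr)\qquad(g=2,\dots,h),\\
\lambda\sum_vb_v-(\lambda+1)\sum_va_v,\qquad(\lambda+2)\sum_va_v-\lambda\sum_vb_v.
\end{gather*}
Let $m=4\lambda$. Let $s$ be $2\lambda$ on the variables that make up the $a_v$, and $2\lambda+3$ on the others. All coefficients are integers of absolute value at most $\lambda+2\le2\lambda-3$. At $s$, the forms in the first line take the value $16\lambda^2=m^2$, and those in the second line take the value $16\lambda h\ge m^2$. Since $4Nr^3n^4=2^{22}\lambda^{12}\le k$, Lemma~\ref{lem:realise} gives a $k$-tangle such that every weight function inducing it makes all these forms positive.

Consider such a weight function. Put $y_v=b_v-a_v$, $\eta=\sum_vy_v$, $\Sigma=\sum_va_v$ and $\mu=\max_va_v$. The last two forms give $\Sigma<\lambda\eta<2\Sigma$. In particular $0<\eta<2\lambda\mu$. The other forms give $|\sum_vH_{gv}y_v|<a_g$ for $g\ge2$. As the $y_v$ are integers and the rows of $H$ are orthogonal,
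\[
h\eta\le h\sum_vy_v^2=\sum_g\Bigl(\sum_vH_{gv}y_v\Bigr)^2\le\eta^2+\mu\Sigma\le\eta^2+\lambda\mu\eta .
\]
Hence $\lambda^2\le\eta+\lambda\mu<3\lambda\mu$. Since $\mu$ is a sum of $16$ weights, some vertex has weight greater than $\lambda/48>k^{1/12}/400$.
\end{proof}

\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

Let $\tau$ be a $k$-tangle in $G=(V,E)$. A weight function $w$ induces $\tau$ if and only if $\langle w,\sigma\rangle<0$ for all $\sigma\in\tau$. Our first lemma follows the proof in \cite{EKT}, but keeps track of the margin.

\begin{lemma}\label{lem:margin}
There is a probability distribution $\pi$ on $V$ with $\langle\pi,\sigma\rangle\le-1/(2k)$ for all $\sigma\in\tau$.
\end{lemma}

\begin{proof}
It suffices to consider the maximal elements $\sigma_1,\dots,\sigma_\ell$ of $\tau$. Let $S_j$ be the separator of $\sigma_j$, choose $v_j$ with $\sigma_j(v_j)=-1$, and put
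\[
\omega_j=2\cdot\mathbf 1_{S_j}+\mathbf 1_{\{v_j\}},\qquad m_{ij}=-\langle\omega_j,\sigma_i\rangle .
\]
Then $m_{ii}=1$. For $i\ne j$ we have $|\sigma_i\vee\sigma_j|\ge k$ by \ref{T2}, and so $|\sigma_i\wedge\sigma_j|\le k-2$ by \eqref{eq:mod}. Comparing the contributions of each vertex, we find
\[
-\langle\mathbf 1_{S_j},\sigma_i\rangle-\langle\mathbf 1_{S_i},\sigma_j\rangle=|\sigma_i\vee\sigma_j|-|\sigma_i\wedge\sigma_j|\ge2 .
\]
Hence $m_{ij}+m_{ji}\ge4-2=2$. So $\sum_{i,j}y_im_{ij}y_j\ge1$ for every probability vector $y$. By the minimax theorem there is a probability vector $x$ with $\sum_jm_{ij}x_j\ge1$ for all $i$. The function $\sum_jx_j\omega_j$ has total weight at most $2k-1$, and normalising it gives $\pi$.
\end{proof}

The number of separations in $\tau$ is not bounded in terms of $k$. To get around this we use an uncrossing argument like that of Grohe and Schweitzer \cite{GS}. Call a function $f\colon V\to\{-1,0,1\}$ \emph{admissible} if $f\le\sigma$ for some $\sigma\in\tau$.

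\begin{lemma}\label{lem:closure}
Let $f$ be admissible. Among the $\sigma\in\tau$ with $\sigma\ge f$, those of least order have a greatest element $f^*$. If $f'\ge f$ is admissible and $f'\not\le f^*$, then $|(f')^*|>|f^*|$.
\end{lemma}

\begin{proof}
Let $\sigma,\rho\ge f$ be elements of $\tau$ of this least order $\ell$. Then $|\sigma\wedge\rho|\ge\ell$ by \ref{T1}. So $|\sigma\vee\rho|\le\ell$ by \eqref{eq:mod}, and $\sigma\vee\rho\in\tau$ by \ref{T2}. This proves the first statement. For the second, $|(f')^*|\le\ell$ would imply $f'\le(f')^*\le f^*$.
\end{proof}

What remains is a sample compression argument in the sense of Littlestone and Warmuth \cite{LW}.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Draw $N\ge4k^2$ vertices $v_1,\dots,v_N$ independently from $\pi$, and let $w(v)$ be the number of times $v$ is drawn.

Suppose that $\langle w,\sigma\rangle\ge0$ for some $\sigma\in\tau$. Start with $f\equiv-1$. As long as $f^*(v_i)<\sigma(v_i)$ for some $i$, raise $f(v_i)$ to $\sigma(v_i)$. This keeps $f\le\sigma$, and by Lemma~\ref{lem:closure} it increases $|f^*|$. So the process stops after at most $k-1$ steps, and then $\sum_if^*(v_i)\ge0$. Given the sample, $f$ is determined by a list of at most $k-1$ pairs, each consisting of a position $i$ and a value in $\{0,1\}$. There are at most $(2N+1)^{k-1}$ such lists.

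Fix a list, and condition on the vertices drawn at its positions. If the list defines an admissible $f$, then $f^*\in\tau$ is now fixed. The remaining terms $f^*(v_i)$ are independent, lie in $[-1,1]$ and have mean at most $-1/(2k)$. For $\sum_if^*(v_i)\ge0$ to hold, their sum must exceed its mean by at least
\[
\frac{N-k+1}{2k}-(k-1)\ge\frac N{4k}.
\]
By Hoeffding's inequality this has probability at most $\exp(-N/(32k^2))$.

So $w$ fails to induce $\tau$ with probability at most $(2N+1)^{k-1}\exp(-N/(32k^2))$. This is less than $1$ when $N$ is a sufficiently large constant multiple of $k^3\log k$.
\end{proof}

\section{Small sets of edges witnessing a tangle}\label{sec:witness}

A set $F$ of edges \emph{witnesses} a tangle $\tau$ in $G$ if, for any three small sides $A_1,A_2,A_3$ of $\tau$, some edge of $F$ lies in none of the $G[A_s]$. Bounds on the size of such sets were given in \cite{GS} and \cite{ABJKW}. The best so far is Seibt's $(3^k-1)/2$, which holds for all submodular order functions \cite{Seibt}. For graphs we obtain a polynomial bound. The proof combines gammoids with Lov\'asz's tensor product method \cite{Lovasz}, as Kratsch and Wahlstr\"om \cite{KW} did for cut problems.

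\begin{theorem}\label{thm:witness}
Every tangle of order $k\ge2$ in a graph without isolated vertices is witnessed by a set of $O(k^{12}\log^3k)$ edges.
\end{theorem}

\begin{proof}
Let $\tau$ be a $k$-tangle in $G=(V,E)$. By Theorem~\ref{thm:upper} it is induced by a weight function $w$ whose support $Z$ has size $O(k^3\log k)$.

Replace each $z\in Z$ by a set $\hat z$ of $k$ copies. Put $\hat v=\{v\}$ for $v\notin Z$, and $\hat A=\bigcup_{v\in A}\hat v$ for $A\subseteq V$. Form a digraph on $\hat V$ by sending an edge from each $v\notin Z$ to every vertex of $\hat u$, for each neighbour $u$ of $v$. Let $\mathbf W$ be its walk matrix. For $A\subseteq V$ let $L_A$ be the row space of $\mathbf W[\hat A,\hat Z]$, a subspace of a space of dimension $d=k|Z|$. By Lemma~\ref{lem:mason} and Menger's theorem, $\dim L_A$ is the least size of a set meeting all directed $\hat A$--$\hat Z$ paths.

We claim that if $A$ is an inclusion-maximal small side of $\tau$ and $u\notin A$, then $L_{\{u\}}\not\subseteq L_A$. Let $(A,B)\in\tau$ and $S=A\cap B$. The copies of the vertices in $Z\cap A$, together with $S\setminus Z$, meet all $\hat A$--$\hat Z$ paths. So if the claim fails, then some set $R$ of at most $k|Z\cap A|+|S\setminus Z|$ vertices meets all paths from $\hat A\cup\hat u$ to $\hat Z$. It must contain all copies of the vertices in $Z\cap A$, and thus has at most $|S\setminus Z|<k$ further elements. Hence $R$ misses a copy of every $z\in Z\setminus A$. In particular $u\notin Z$.

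Put $S'=(R\setminus\hat Z)\cup(S\cap Z)$, so that $|S'|\le|S|$. Consider a path in $G$ from $A\cup\{u\}$ to $Z\setminus A$ that meets these two sets only in its ends. If it starts in $Z$, then it starts in $S\cap Z$. Otherwise it yields a directed path ending in a copy outside $R$, and so it meets $R\setminus\hat Z$. In both cases it meets $S'$.

Thus $G$ has a separation $(C,D)$ with separator $S'$ such that $A\cup\{u\}\subseteq C$ and $Z\setminus A\subseteq D$. As $S'\cap Z=S\cap Z$, we have $Z\cap C=Z\cap A$ and $Z\cap D=Z\cap B$. So $w(C)<w(D)$, and hence $(C,D)\in\tau$. This contradicts the maximality of $A$ and proves the claim.

Regard each edge $e$ as a set of two vertices. The spaces $L_e\otimes L_e\otimes L_e$ lie in a space of dimension $d^3$. So there is a set $F$ of at most $d^3$ edges whose spaces span the same subspace as those of all edges.

Let $A_1,A_2,A_3$ be small sides, without loss of generality maximal ones. As $G$ has no isolated vertices, some edge $e$ lies in no $G[A_s]$. By the claim there are linear forms $\varphi_s$ that vanish on $L_{A_s}$ but not on $L_e$. Then $\varphi_1\otimes\varphi_2\otimes\varphi_3$ does not vanish on $L_e\otimes L_e\otimes L_e$. So for some $f\in F$ it does not vanish on $L_f\otimes L_f\otimes L_f$, and this edge $f$ lies in no $G[A_s]$.
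\end{proof}

\section{Proofs of Theorems~\ref{thm:minor} and~\ref{thm:edge}}\label{sec:edge}

Let $G$ be a graph, $T\subseteq V(G)$ and $k\ge1$. A \emph{demand} is a pair $\alpha=(X,Y)$ of subsets of $T$ with $\kappa_G(X,Y)\le k$. A separation $(A,B)$ is \emph{tight} for $\alpha$ if $X\subseteq A$, $Y\subseteq B$ and its order is $\kappa_G(X,Y)$. A vertex is \emph{essential} for $\alpha$ if it lies in the separator of a tight separation. By Menger's theorem, this holds if and only if every system of $\kappa_G(X,Y)$ disjoint $X$--$Y$ paths uses that vertex.

\subsection{Few demands suffice}

\begin{lemma}\label{lem:krull}
Let $H_0$ be a graph and $U\subseteq V(H_0)$. For $i=1,\dots,p$ let $H_i$ arise from $H_{i-1}$ by deleting a vertex outside $U$. If for each $i$ there are $X,Y\subseteq U$ with $\kappa_{H_i}(X,Y)<\kappa_{H_{i-1}}(X,Y)$, then $p\le|U|^2$.
\end{lemma}

\begin{proof}
Replace every edge by two opposite directed edges, and let $\mathbf W_i$ be the $U\times U$ submatrix of the walk matrix of $H_i$. Let $\mathfrak p_i$ be the ideal of those polynomials in $\mathbb Q[y_{ab}:a,b\in U]$ that vanish when the entries of $\mathbf W_i$ are substituted for the $y_{ab}$. This ideal is prime, because the entries lie in a power series ring, which is an integral domain.

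Setting the indeterminates at the deleted vertex to zero turns $\mathbf W_{i-1}$ into $\mathbf W_i$. Hence $\mathfrak p_{i-1}\subseteq\mathfrak p_i$. By Lemma~\ref{lem:mason}, some minor vanishes for $\mathbf W_i$ but not for $\mathbf W_{i-1}$, so the inclusion is strict. The lemma follows since the polynomial ring has Krull dimension $|U|^2$.
\end{proof}

\begin{lemma}\label{lem:few}
There is a set $\mathcal D$ of at most $(k+1)^2|T|^2$ demands such that every vertex outside $T$ that is essential for some demand is essential for a demand in $\mathcal D$.
\end{lemma}

\begin{proof}
Choose demands $\alpha_1,\dots,\alpha_p$ and vertices $v_1,\dots,v_p\notin T$, for as long as possible, so that $v_i$ is essential for $\alpha_i$ but for none of $\alpha_1,\dots,\alpha_{i-1}$. It suffices to bound $p$.

Replace every vertex of $G$ by $k+1$ copies, and join copies of adjacent vertices. Write $\hat X$ for the set of copies of the vertices in $X$. Now delete one copy of each of $v_p,v_{p-1},\dots,v_1$, in this order. At any stage, a set separates $\hat X$ from $\hat Y$ if and only if it contains all remaining copies of the vertices of some set $S$ that separates $X$ from $Y$ in $G$.

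Let $\alpha_i=(X,Y)$ and $\kappa=\kappa_G(X,Y)$, and consider the stage just before the copy of $v_i$ is deleted. Only $v_{i+1},\dots,v_p$ have lost a copy, and these are not essential for $\alpha_i$. So a separating set $S$ of size $\kappa$ still has $(k+1)\kappa$ copies. A larger one has at least $k(\kappa+1)\ge(k+1)\kappa$ copies. After the deletion, a set $S$ of size $\kappa$ containing $v_i$ has fewer. Thus each deletion lowers the connectivity between two subsets of $\hat T$, and Lemma~\ref{lem:krull} gives $p\le|\hat T|^2$.
\end{proof}

\subsection{Two demands}
Chekuri and Chuzhoy \cite{CC} proved that two linkages of size $k$ can be rerouted so that their union has $O(k^4)$ vertices of degree greater than two. We need a statement of the same kind for essential vertices.

\begin{lemma}\label{lem:two}
Let $\alpha$ and $\beta$ be demands. At most $10k^3$ vertices are essential for $\alpha$ and have a neighbour that is essential for $\beta$ but not for $\alpha$.
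\end{lemma}

\begin{proof}
By \eqref{eq:mod}, the tight separations for $\alpha$ are closed under $\vee$ and $\wedge$. Let $\sigma_0<\dots<\sigma_\ell$ be a maximal chain of them, so that $\sigma_0$ is the least and $\sigma_\ell$ the greatest.

For any separation $\rho$ put $\rho^{(i)}=\sigma_i\vee(\sigma_{i+1}\wedge\rho)$. This lies between $\sigma_i$ and $\sigma_{i+1}$, so its order is at least $|\sigma_i|$, with equality only if it is tight. By \eqref{eq:mod},
\begin{equation}\label{eq:mono}
|\sigma_{i+1}\wedge\rho|-|\sigma_i\wedge\rho|=|\rho^{(i)}|-|\sigma_i|\ge0 .
\end{equation}
If $\sigma_i(x)=-1$ and $\sigma_{i+1}(x)=1$, then $\rho^{(i)}(x)=\rho(x)$. It follows that every vertex $x$ essential for $\alpha$ is a zero of some $\sigma_i$. For otherwise such a jump occurs at some $i$, and a tight $\rho$ with $\rho(x)=0$ gives a tight separation $\rho^{(i)}$ strictly between $\sigma_i$ and $\sigma_{i+1}$.

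Choose a maximal chain $\rho_0<\rho_1<\cdots$ for $\beta$ in the same way. By \eqref{eq:mono} for both demands, $g(i,j)=|\sigma_i\wedge\rho_j|$ is non-decreasing in $i$ and in $j$. Its values lie between $0$ and $2k$.

Let $v$ be a vertex as in the statement, with neighbour $x$. At most $2k$ vertices are zeros of $\sigma_0$ or $\sigma_\ell$, so assume that $\sigma_0(v)=-1$ and $\sigma_\ell(v)=1$. Then $\sigma_0(x)\le0\le\sigma_\ell(x)$. As $x$ is not essential for $\alpha$, there is an $i$ with $\sigma_i(x)=-1$ and $\sigma_{i+1}(x)=1$. Call $i$ the \emph{position} of $v$. We have $\sigma_i(v)\le0\le\sigma_{i+1}(v)$, and $v$ is a zero of some member of the chain, so it is a zero of $\sigma_i$ or $\sigma_{i+1}$. Hence each position occurs for at most $2k$ vertices. It remains to show that at most $4k^2$ positions occur.

For each position $i$ that occurs, fix a corresponding $x$ and an index $j_i$ with $\rho_{j_i}(x)=0$. Then $x$ is a zero of $\rho_{j_i}^{(i)}$, which is therefore not tight for $\alpha$. So $g(i+1,j_i)>g(i,j_i)$ by \eqref{eq:mono}. Since $g$ is monotone with values between $0$ and $2k$, every non-decreasing subsequence of $(j_i)$ has at most $2k$ terms. The separations $-\rho_j$ form a maximal chain, in reverse order, for the demand obtained by swapping the two sets of $\beta$. So the same bound holds for non-increasing subsequences. By the Erd\H os--Szekeres theorem, the sequence has at most $4k^2$ terms.
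\end{proof}

\begin{proposition}\label{prop:sparse}
Put $R=(k+1)^2|T|^2$. Suppose that all vertices outside $T$ have degree at least $3$, and that more than $20k^3R^3$ edges have an end outside $T$. Then one of these edges $e$ satisfies $\kappa_{G-e}(X,Y)=\kappa_G(X,Y)$ for all demands $(X,Y)$.
\end{proposition}

\begin{proof}
Suppose not. Subdivide every edge once; this changes neither the demands nor their connectivities. Apply Lemma~\ref{lem:few} to the subdivided graph to obtain $\mathcal D$, with $|\mathcal D|\le R$.

Let $v\in V(G)\setminus T$. By assumption, each neighbour of $v$ in the subdivided graph is essential for some demand, and hence for one in $\mathcal D$. If such a neighbour is essential for $\alpha$, then every maximum system of paths for $\alpha$ passes through it and thus uses the edge joining it to $v$. So $v$ is essential for $\alpha$, and at most two neighbours of $v$ are.

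It follows that $v$ has degree at most $2R$. As its degree is at least $3$, it also follows that $v$ is counted in Lemma~\ref{lem:two} for some $\alpha,\beta\in\mathcal D$. Hence there are at most $10k^3R^2$ such vertices $v$. They are incident with at most $20k^3R^3$ edges of $G$, a contradiction.
\end{proof}

\subsection{Deleting an edge}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
Let $F$ be a set of edges witnessing $\tau$ as in Theorem~\ref{thm:witness}, and let $T$ be the set of their ends. With $R=(k+1)^2|T|^2$ we have
\[
|T|^2+20k^3R^3\in O(k^{81}\log^{18}k),
\]
so we can choose $M(k)\in O(k^{82})$ larger than this number. Let $e$ be the edge provided by Proposition~\ref{prop:sparse}. It has an end outside $T$, so $e\notin F$.

Let $\tau'$ consist of the separations $(A',B')$ of $G-e$ of order less than $k$ for which $A'\cap T$ is contained in a small side of $\tau$. Clearly $\tau\subseteq\tau'$. No three small sides of $\tau'$ cover $G-e$, since they would cover $F$, and then so would three small sides of $\tau$. In particular, $\tau'$ never contains both $(A',B')$ and $(B',A')$.

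It remains to show that it contains one of the two whenever their order is less than $k$. Put $X=A'\cap T$ and $Y=B'\cap T$. Then $\kappa_G(X,Y)\le\kappa_{G-e}(X,Y)+1\le k$, so $(X,Y)$ is a demand. By the choice of $e$ we have $\kappa_G(X,Y)=\kappa_{G-e}(X,Y)<k$. So $G$ has a separation $(A,B)$ of order less than $k$ with $X\subseteq A$ and $Y\subseteq B$, and one of $A$ and $B$ is a small side of $\tau$.
\end{proof}

Vertices of small degree are handled by the following reductions from \cite{ABJKW}.

\begin{lemma}[{\cite[Section~3 and Lemmas~8.1--8.3]{ABJKW}}]\label{lem:reduce}
Let $\tau$ be a tangle of order $k\ge3$ in $G$. In each of the following cases there is a graph $G'$ as described, with a $k$-tangle $\tau'$ whose lift is $\tau$, such that every weight function inducing $\tau'$ induces $\tau$ when extended by zero.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $G$ is disconnected, and $G'$ is one of its components.
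\item $G$ has a vertex of degree $1$, and $G'$ arises by deleting the edge at it.
\item $G$ has a vertex of degree $2$, and $G'$ arises by suppressing it.
\item For some edge $e$, the graph $G'=G-e$ has a $k$-tangle containing $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
Apply Lemma~\ref{lem:reduce} for as long as possible. Each step decreases $|V(G)|+|E(G)|$, so we end with a $k$-tangle $\tau'$ in a topological minor $G'$ to which none of the cases applies. Then $G'$ is connected and has minimum degree at least $3$. By Theorem~\ref{thm:edge} it has fewer than $M(k)$ edges. The statements about the lift and about weight functions hold at each step, and hence for $\tau'$ and $\tau$.
\end{proof}

\end{document}
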